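\documentclass{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\thr}{\varsigma}
\newcommand{\ang}[1]{\langle #1 \rangle}
\newcommand{\set}[2]{\left\{ #1 \, : \, #2 \right\}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\SL}{\operatorname{SL}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Sublevel Estimates for the Lie Bracket and Sharp Multiplier Theorems on Two-Step Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper addresses the problem, posed by Martini and M\"uller, of proving a Mihlin--H\"ormander theorem with the Euclidean smoothness threshold $d/2$ for sub-Laplacians on two-step stratified groups of topological dimension $d$. Such a theorem is shown to hold on every group whose second layer has dimension at most four, and hence on every group of dimension at most eight. The corresponding numbers were previously two and seven, and the new ones are best possible. The threshold is also $d/2$, in any dimension, whenever the bracket has constant rank. These results come from a single bound, valid on all two-step groups, which is expressed through the ranks and sublevel sets of the bracket. Its proof adapts the geometric differential inequalities behind Gressman's sublevel estimates for form-valued functions.
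\end{abstract}

\tableofcontents

\section{Introduction}

Suppose $G$ is a two-step stratified group. That is, $G$ is connected and simply connected, and its Lie algebra splits as $\g_1 \oplus \g_2$, where $\g_2 = [\g_1,\g_1]$ is nontrivial and central. Let $n := \dim \g_1$ and $m := \dim \g_2$, so that $G$ has topological dimension $d := n+m$ and homogeneous dimension $Q := n + 2m$. A basis $X_1,\ldots,X_n$ of $\g_1$ determines a sub-Laplacian $L := -\sum_j X_j^2$ and an inner product in which the basis is orthonormal. Each $\mu \in \g_2^*$ then gives rise to a skew-symmetric map $J_\mu$ on $\g_1$ by means of the formula
\begin{equation} \ang{J_\mu x, x'} = \mu([x,x']). \label{jdef} \end{equation}

The question to be studied is how much smoothness a multiplier $F$ needs in order for $F(L)$ to be bounded on $L^p(G)$. Following \cite{mm16}, let $\thr_+$ be the infimum of those $s$ for which
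\begin{equation} \sup_{t>0} \| F(tL) \|_{L^1 \to L^1} \leq C \|F\|_{H^s(\R)} \quad \text{whenever } \supp F \subset [-1,1]. \label{l1bound} \end{equation}
Fix a nonzero $\varphi \in C_c^\infty((0,\infty))$. Let $\thr$ be the infimum of those $s$ for which the weak $(1,1)$ norm of $F(L)$ is always controlled by $\sup_{t \geq 0} \|F(t \cdot) \varphi\|_{H^s}$. Let $\thr_-$ be the infimum of those $s$ for which, for each $p \in (1,\infty)$, the $L^p$ operator norm of $F(L)$ is always controlled by the same expression with the $L^\infty$ Sobolev norm of order $s$ in place of $H^s$. Christ \cite{christ} and Mauceri and Meda \cite{mame} proved that $\thr \leq Q/2$. Martini and M\"uller \cite[Theorem 3]{mm16} proved that
\begin{equation} d/2 \leq \thr_- \leq \thr \leq \thr_+ < Q/2 \label{chain} \end{equation}
on every two-step group; see \cite{mmn} for a far more general lower bound.

The discovery that the threshold can equal $d/2$ is due to M\"uller and Stein \cite{ms} and to Hebisch \cite{hebisch}. It was extended to M\'etivier groups and their products \cite{hebisch,hz,martini12}, to the free group on three generators \cite{mm13}, and to Heisenberg--Reiter groups \cite{martini15}. In \cite{mm14}, Martini and M\"uller treated all groups with $m \leq 2$ or $d \leq 7$ and recorded the general case as an open problem. More recent work has concerned $p$-specific estimates on certain degenerate groups \cite{niedorf}, the wave equation on M\'etivier groups \cite{mm24}, and the Engel group, which has step three \cite{hy}. The ranges $m \leq 2$ and $d \leq 7$ do not appear to have been enlarged since.

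The obstacle is that the eigenvalues and eigenprojections of $J_\mu$ are singular algebraic functions of $\mu$. In \cite{mm14} their singularities are resolved by Puiseux expansions when $m=2$ and are examined case by case when $d \leq 7$. The present approach comes instead from Gressman's work \cite{gressman24,gressman19} on uniform sublevel estimates. The principle there is that any family of bounded algebraic functions of controlled complexity on a set can be differentiated, with bounded results, along a frame of vectors whose volume is comparable to the measure of the set. No description of the singularities is needed. Here this principle is applied to the jets of the resolvents of $J_\mu$. The resulting frames consist of directions in which $J_\mu$ moves almost tangentially to its own $\operatorname{GL}(n,\R)$-orbit, and these turn out to be directions in which the kernel of $F(L)$ is well localized.

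\subsection{Main Result}

Two features of the bracket enter the statement. The first is the minimal rank
\[ \rho := \min_{\mu \neq 0} \operatorname{rank} J_\mu, \]
which is always at least $2$. The bracket is said to have constant rank when every nonzero $\mu$ attains the minimum. The second feature is the size of its sublevel sets.

\begin{definition}
A number $\kappa \geq 0$ is called a sublevel exponent for $G$ when there is a constant $C$ such that, for all $\delta > 0$,
\begin{equation} \left| \set{(\mu,x) \in \g_2^* \times \g_1}{ |\mu| \leq 1, \ |x| \leq 1, \ |J_\mu x| \leq \delta} \right| \leq C \delta^\kappa. \label{sublevel} \end{equation}
\end{definition}

Neither $\rho$ nor the set of sublevel exponents depends on the choice of $L$.

\begin{theorem} \label{mainthm}
Let $L$ be any sub-Laplacian on a two-step stratified group $G$, and let $\kappa$ be a sublevel exponent for $G$. Set $\gamma := 0$ if the bracket has constant rank, and otherwise set
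\[ \gamma := \max \big\{ 0, \ m - 1 - \max\{\kappa,\rho+1\} \big\}. \]
Then \eqref{l1bound} holds for all $s > (d+\gamma)/2$. Consequently
\[ \frac{d}{2} \leq \thr_- \leq \thr \leq \thr_+ \leq \frac{d + \gamma}{2}. \]
\end{theorem}

\subsection{Principal Application: Groups of Small Dimension}

Theorem \ref{mainthm} makes it possible to determine exactly the dimensions in which the Euclidean threshold is universal.

\begin{theorem} \label{smallthm}
If $m \leq 4$, and in particular if $d \leq 8$, then every sub-Laplacian on $G$ satisfies
\[ \thr_- = \thr = \thr_+ = d/2. \]
For $s > d/2$, the constant in \eqref{l1bound} then depends only on $d$ and $s$. Neither $4$ nor $8$ can be increased: for each $d \geq 9$ there is a group with $m=5$ and a sub-Laplacian on it for which all three thresholds equal $(d+1)/2$.
\end{theorem}

There are also consequences in arbitrary dimensions. As in \cite{gressman24}, call the bracket semistable when the orbit of the trilinear form $(x,x',\mu) \mapsto \mu([x,x'])$ under $\SL(n,\R) \times \SL(n,\R) \times \SL(m,\R)$ is bounded away from zero.

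\begin{corollary} \label{maincor}
Every sub-Laplacian on every two-step stratified group satisfies $\thr_+ \leq \frac12 \max\{d,Q-4\}$. All three thresholds equal $d/2$ under any one of the following conditions:
\begin{enumerate}
\item The bracket has constant rank.
\item The minimal rank satisfies $\rho \geq m-2$.
\item The bracket is semistable and $n \geq 2m-2$.
\end{enumerate}
\end{corollary}

\subsection{Notation and Summary}

The basis $X_1,\ldots,X_n$ identifies $\g_1$ with $\R^n$. The map $\mu \mapsto J_\mu$ is injective, so $\g_2^*$ and $\g_2$ may be identified with $\R^m$ in such a way that $|\mu|$ is the Hilbert--Schmidt norm of $J_\mu$. Points of $G$ are written $(x,u) \in \R^n \times \R^m$ in exponential coordinates, and
\[ f^\mu(x) := \int f(x,u) e^{-i \mu \cdot u} \, du. \]
The operator norm of a matrix is denoted $\|\cdot\|$, the Lebesgue measure of a set is denoted $|\cdot|$, and $\partial_\nu$ is the derivative in the direction $\nu$. Unless otherwise indicated, the constants $c$ and $C$, and those implicit in $\lesssim$ and $\approx$, depend only on $n$, $m$, and any subscripts.

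Section \ref{prepsec} contains a Plancherel estimate, a localization lemma for kernels, and two algebraic facts. Section \ref{proofsec} establishes the differential inequalities and proves Theorem \ref{mainthm}. Section \ref{appsec} deduces Corollary \ref{maincor} and the positive part of Theorem \ref{smallthm}. Section \ref{examplesec} shows that the dimensions in Theorem \ref{smallthm} are optimal, and Section \ref{remarksec} collects some remarks.

\section{Preparatory Tools and Computations} \label{prepsec}

\subsection{The Fibers of the Sub-Laplacian}

Since $X_j = \partial_{x_j} + \frac12 [x,X_j] \cdot \nabla_u$, one has $(Lf)^\mu = L^\mu f^\mu$, where
\[ L^\mu := \sum_{j=1}^n P_j^2, \qquad P := -i \nabla_x + \tfrac12 J_\mu x. \]
The commutation relations $[P_j,P_l] = i (J_\mu)_{jl}$ imply that
\begin{equation} L^\mu \geq \|J_\mu\| \geq |\mu|/\sqrt{n}. \label{gap} \end{equation}
For $\Re z > 0$, let $p_z$ be the convolution kernel of $e^{-zL}$. Split $\R^n$ into orthogonal planes on which $J_\mu$ has eigenvalues $\pm i b_j$, together with one line in $\ker J_\mu$ if $n$ is odd. Mehler's formula (see \cite[Section 2]{mm16}) states that $p_z^\mu$ is the product of the functions
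\begin{equation} \frac{b_j}{4 \pi \sinh (z b_j)} \exp \left( - \frac{b_j}{4} \coth (z b_j) |x_j|^2 \right) \label{mehler} \end{equation}
on these planes and of the Euclidean heat kernel on the line. In particular $p_1^\mu$ is a Gaussian whose coefficients are analytic functions of the matrix $J_\mu$. It therefore depends smoothly on $\mu$ in the Schwartz topology, with uniform bounds for $|\mu| \lesssim 1$.

Given bounded functions $H$ on $\R$ and $\chi$ on $\R^m$, define $K[H,\chi]$ by
\[ K[H,\chi]^\mu := \chi(\mu) H(L^\mu) p_1^\mu. \]
If $F(\tau) = e^{-\tau} H(\tau)$, then $K[H,1]$ is the convolution kernel of $F(L)$. For $\Omega \subset \R^m$, let $\Omega^* := \set{a \mu}{1 \leq a \leq 2, \ \mu \in \Omega}$.

\begin{proposition} \label{plancherel}
If $\chi$ is supported in a compact set $\Omega$, then
\[ \| K[H,\chi] \|_2 \lesssim \|\chi\|_\infty |\Omega^*|^{1/2} \|H\|_2. \]
\end{proposition}
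\begin{proof}
Let $\varpi_\mu$ be $e^{2\tau}$ times the spectral measure of $L^\mu$ in the vector $p_1^\mu$, and let $F(\tau) := e^{-\tau} H(\tau)$. Then
\[ h(\mu) := \|H(L^\mu) p_1^\mu\|_2^2 = \int |F|^2 \, d \varpi_\mu. \]
By the semigroup law and \eqref{mehler}, for every $r > 0$,
\[ \int e^{-2 r \tau} d \varpi_\mu(\tau) = \|p_r^\mu\|_2^2 = (8 \pi r)^{-n/2} \prod_j \frac{2 r b_j}{\sinh (2 r b_j)}. \]
It follows that $\varpi_\mu([0,T]) \lesssim T^{n/2}$ for all $T>0$. By uniqueness of Laplace transforms, it also follows that $h(\mu/a) = a^{-n/2} \int |F(\tau/a)|^2 d \varpi_\mu(\tau)$. Thus, for each $a \in [1,2]$,
\[ \int_\Omega h(\mu) \, d \mu = a^{-m} \int_{a \Omega} h(\mu/a) \, d \mu \leq \int_{\Omega^*} \int |F(\tau/a)|^2 \, d \varpi_\mu(\tau) \, d \mu. \]
Averaging with respect to $da/a$ and using $n \geq 2$ gives
\[ \int_\Omega h(\mu) \, d\mu \lesssim \int_{\Omega^*} \int_0^\infty |F(\tau)|^2 \varpi_\mu([\tau,2\tau]) \frac{d \tau}{\tau} \, d\mu \lesssim |\Omega^*| \, \|H\|_2^2. \]
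Plancherel's theorem in $u$ finishes the proof.
\end{proof}

\subsection{Localization of Kernels}

As in \cite{mm14}, the kernel will be cut into pieces according to the value of $\mu$. The next definition lists what will be required of each piece.

\begin{definition} \label{celldef}
Let $R \geq 2$. A cell at scale $R$ consists of a smooth function $\chi$ on $\R^m$, a compact set $\Omega \subset \{|\mu| \leq C\}$, and symmetric convex bodies $B \subset \R^m$ and $\Gamma \subset \R^n$ with the following properties:
\begin{enumerate}
\item One has $\supp \chi + B \subset \Omega$. Every $\nu \in B$ satisfies $|\nu| \leq 1/R$ and $|\partial_\nu^j \chi| \lesssim_j 1$ for all $j \geq 0$.
\item For each $\mu \in \Omega$ and $\nu \in B$, there are real matrices $A,A',E$ with
\begin{equation} J_\nu = A J_\mu + J_\mu A' + E, \qquad \|A\| + \|A'\| \lesssim R^{-1}, \quad \|E\| \lesssim R^{-2}. \label{tangent} \end{equation}
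\item For each $\mu \in \Omega$, the body $\Gamma$ contains $\set{x}{|x| \leq R, \ |J_\mu x| \leq 1}$.
\end{enumerate}
\end{definition}

Condition \eqref{tangent} says that, up to a small error, moving $\mu$ in the direction $\nu$ has the same effect as changing coordinates on $\g_1$. The following lemma converts this into spatial localization.

\begin{lemma} \label{locallemma}
Suppose that $H \in L^2(\R)$ and $\widehat H$ is supported in $[-R,R]$. For every cell at scale $R$ and every $\epsilon > 0$,
\[ \| K[H,\chi] \|_1 \lesssim_\epsilon R^\epsilon \left( \frac{|\Gamma| \, |\Omega^*|}{|B|} \right)^{1/2} \|H\|_2. \]
\end{lemma}
\begin{proof}
The operator $L^\mu$ is the Weyl quantization of the quadratic form $|v|^2$, where $v := \xi + \frac12 J_\mu x$. The propagator $e^{-itL^\mu}$ is therefore metaplectic. It acts on Schwartz functions smoothly in $(t,\mu)$, and conjugation by it composes Weyl symbols with the Hamiltonian flow (see \cite[Chapter 4]{folland}). This flow is
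\[ \dot x = 2 v, \qquad \dot v = 2 J_\mu v. \]
Both $|v|$ and $v - J_\mu x$ are conserved. (The second conservation law reflects the difference between left- and right-invariant vector fields, which underlies the weighted estimates in \cite{hebisch}.) If $|x(0)|, |\xi(0)| \leq 1$ and $\mu \in \Omega$, it follows that
\begin{equation} |v(t)| \lesssim 1, \qquad |J_\mu x(t)| \lesssim 1, \qquad |x(t)| \lesssim R \qquad \text{for } |t| \leq R. \label{flow} \end{equation}

Fix $|t| \leq R$ and let $g^\mu := \chi(\mu) p_1^\mu$. The first step is to bound moments in $x$. Suppose $y$ belongs to the polar body $\Gamma^\circ$. By \eqref{flow} and property 3, $y \cdot x(t)$ is a linear form in the initial data with bounded coefficients. Hence
\begin{equation} \| (y \cdot x)^N e^{-itL^\mu} g^\mu \|_2 \lesssim_N 1. \label{xmoment} \end{equation}

The second step is to bound derivatives in $\mu$. Fix $\nu \in B$. The operator $\partial_\nu L^\mu$ has Weyl symbol $\ang{J_\nu x, v}$, so Duhamel's formula gives
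\begin{equation} i \partial_\nu \left( e^{-itL^\mu} g^\mu \right) = e^{-itL^\mu} (i \partial_\nu + \Lambda^\mu) g^\mu, \label{duhamel} \end{equation}
and likewise for any other smooth family of Schwartz functions in place of $g^\mu$. Here $\Lambda^\mu$ is the Weyl quantization of the following quadratic form in the initial data:
\[ \int_0^t \ang{J_\nu x(t'), v(t')} \, dt'. \]
For $\mu \in \Omega$, substituting \eqref{tangent} and using $\dot v = 2 J_\mu v$ yields
\[ \ang{J_\nu x, v} = \ang{A J_\mu x, v} + \ang{A' v, v} + \ang{E x, v} - \frac12 \frac{d}{dt'} \ang{A' x, v}. \]
By \eqref{flow}, the first three terms on the right are $O(R^{-1})$, and $\ang{A'x,v} = O(1)$. The coefficients of $\Lambda^\mu$ are therefore $O(1)$ throughout $\Omega$.

Now fix $\mu \in \supp \chi$ and let $f(r)$ be one of the coefficients of $\Lambda^{\mu + r \nu}$. By property 1, $|f| \lesssim 1$ on $[-1,1]$. The function $f$ is also entire. For complex $|r| \leq 2$ and real $|t'| \leq R$,
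\[ \| \exp (2 t' (J_\mu + r J_\nu)) \| \leq \exp( 2 |t'| |r| \|J_\nu\|) \leq e^4, \]
so $|f(r)| \lesssim R^2 |\nu| \leq R$ on this disk. Every derivative of $f$ is thus $O(R)$ on $[-1,1]$. The interpolation inequality
\[ \|f^{(j)}\|_\infty \lesssim_{M} \|f\|_\infty^{1-j/M} \|f\|_{C^M}^{j/M} \]
on $[-1,1]$, with $M$ large, now shows that $|f^{(j)}(0)| \lesssim_{j,\epsilon'} R^{\epsilon'}$ for every $\epsilon' > 0$. Iterating \eqref{duhamel} and using property 1 again gives
\begin{equation} \| \partial_\nu^N ( e^{-itL^\mu} g^\mu ) \|_2 \lesssim_N R^{1/2}. \label{umoment} \end{equation}

To conclude, write $K := K[H,\chi]$ and let
\[ w(x,u) := \sup_{y \in \Gamma^\circ} |y \cdot x| + \sup_{\nu \in B} |\nu \cdot u|. \]
By John's theorem, each supremum is comparable to a maximum over boundedly many vectors, and $|\{w \leq r\}| \lesssim r^d |\Gamma|/|B|$. Express $H(L^\mu)$ as an integral of propagators against $\widehat H$, and note that $\|\widehat H\|_1 \lesssim R^{1/2} \|H\|_2$. Then \eqref{xmoment}, \eqref{umoment}, and Plancherel's theorem give
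\[ \|w^N K\|_2 \lesssim_N R \, |\Omega|^{1/2} \|H\|_2. \]
Apply the Cauchy--Schwarz inequality separately on $\{w \leq R^{\epsilon/d}\}$, where Proposition \ref{plancherel} is used, and on the complement of this set. For $N > d$ the result is
\[ \|K\|_1 \lesssim_N \left( R^{\epsilon/2} + R^{1 - (N - d/2)\epsilon/d} \right) \left( \frac{|\Gamma| \, |\Omega^*|}{|B|} \right)^{1/2} \|H\|_2, \]
and it remains only to take $N$ large.
\end{proof}

\subsection{Two Algebraic Facts}

The first fact shows that \eqref{tangent} can be verified by differentiating resolvents. For $k \geq 1$ a power of two, let $S_k := \{1, \frac12, \frac14, \ldots, \frac1k\}$.

\begin{proposition} \label{resolventprop}
Let $J$ and $M$ be real $n \times n$ matrices, with $J$ skew-symmetric and $\|J\| \lesssim 1$. Suppose that
\[ \| \sigma (\sigma + J)^{-1} M (\sigma + J)^{-1} \| \lesssim 1 \quad \text{for all } \sigma \in S_k. \]
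Then $M = AJ + JA' + E$ for real matrices with $\|A\| + \|A'\| \lesssim 1$ and $\|E\| \lesssim 1/k$.
\end{proposition}
\begin{proof}
Work in an orthonormal basis of $\C^n$ in which $J$ is diagonal, with entries $i \beta_j$. Given $j$ and $l$, let $\beta := \max\{|\beta_j|, |\beta_l|, 1/k\}$ and choose $\sigma \in S_k$ with $\sigma \approx \beta$. The hypothesis gives
\[ |M_{jl}| \lesssim \sigma^{-1} |\sigma + i \beta_j| \, |\sigma + i \beta_l| \lesssim \beta. \]
Assign this entry to $AJ$ if $\beta = |\beta_l|$, otherwise to $JA'$ if $\beta = |\beta_j|$, and to $E$ in the remaining case. Then return to the standard basis and take real parts.
\end{proof}

The second fact is standard (compare \cite[Lemma 11.1.4]{hormander}), and its short proof is included for convenience.

\begin{proposition} \label{zeroprop}
Let $1 \leq \ell \leq m$, and let $D$ be a polynomial on $\C^\ell$ of degree at most $n$ with no real zeros. The set of $\theta \in [-2,2]^\ell$ lying within distance $\delta$ of a complex zero of $D$ has measure $\lesssim \delta$.
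\end{proposition}
\begin{proof}
Fix a finite set of real unit vectors $\omega$ on which no nonzero homogeneous polynomial of degree at most $n$ vanishes identically. Suppose that, for every such $\omega$, the polynomial $\zeta \mapsto D(\theta + \zeta \omega)$ has no root with $|\zeta| \leq M \delta$. Factoring it shows that $|\partial_\omega^j D(\theta)| \lesssim (M\delta)^{-j} |D(\theta)|$. The same bound follows for all partial derivatives of order $j$. If $M$ is a large constant, Taylor's formula then rules out zeros within distance $\delta$ of $\theta$.

Each $\theta$ in the set in question therefore has such a root for some $\omega$. On any line parallel to $\omega$, the points with this property lie in at most $n$ intervals of length $2M\delta$. Fubini's theorem completes the proof.
\end{proof}

\section{Proof of Theorem \ref{mainthm}} \label{proofsec}

\subsection{Differential Inequalities for the Resolvents}

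Let $\ell := m-1$, and let $k \geq 1$ be a power of two. For $\theta \in \C^\ell$ and $\sigma \in S_k$, define
\[ J(\theta) := J_{(1,\theta)}, \qquad D_\sigma(\theta) := \det (\sigma + J(\theta)), \qquad \Phi_\sigma(\theta) := \sigma (\sigma + J(\theta))^{-1}. \]
For real $\theta$, skew-symmetry gives $D_\sigma(\theta) > 0$ and $\|\Phi_\sigma(\theta)\| \leq 1$. Let $Z \subset \C^\ell$ be the union of the zero sets of the $D_\sigma$, and let
\[ r(\theta) := \min\{1, \dist(\theta,Z)\}, \qquad \theta \in \R^\ell. \]
A Neumann series shows that $r \geq 1/k$.

Let $\mathcal W$ be the family of maximal dyadic cubes $I \subset [-2,2]^\ell$ whose side length $\delta_I$ is at most $(100m)^{-1} \inf_I r$. Write $\theta_I$ for the center of $I$, and $\mathcal W_\delta$ for the set of cubes of side $\delta$. This is a Whitney decomposition. The cubes tile $[-2,2]^\ell$, and $r \approx \delta_I \gtrsim 1/k$ on $3I$. There are smooth functions $\phi_I$ supported in $2I$ which sum to $1$ on $[-2,2]^\ell$ and satisfy $|\partial^\alpha \phi_I| \lesssim_\alpha \delta_I^{-|\alpha|}$.

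Each cube carries a norm on $\R^\ell$, namely
\[ N_I(\eta) := |\eta| + \sup_{\theta \in 3I} \max_{\sigma \in S_k} \| \partial_\eta \Phi_\sigma(\theta) \|. \]
Its unit ball will be called $B_I$. When $m=1$, it is understood that there is a single cube, with $\delta_I = |I| = |B_I| = 1$.

The balls $B_I$ may be very eccentric, and nothing is known about their orientation. The next lemma says that, taken together, they are nevertheless large enough. The proof of \eqref{packing} is the first-generation case of Gressman's construction of vector fields \cite[Theorem 3]{gressman24} (see also \cite{gressman19}), applied to the jets of the $\Phi_\sigma$. This case is short enough to be proved directly.

\begin{lemma} \label{packlemma}
For every $I \in \mathcal W$, one has $N_I(\eta) \lesssim |\eta|/\delta_I$. For every $\delta$,
\begin{equation} \sum_{I \in \mathcal W_\delta} \frac{|I|}{|B_I|} \lesssim (\log 2k)^\ell \label{packing} \end{equation}
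and
\begin{equation} \# \mathcal W_\delta \lesssim \delta^{1-\ell} \log 2k. \label{counting} \end{equation}
If the bracket has constant rank, then $\# \mathcal W$ is bounded by a constant which depends only on $G$ and $L$.
\end{lemma}
\begin{proof}
It may be assumed that $\ell \geq 1$. Fix $I \in \mathcal W_\delta$. Every point of $3I$ lies within distance $r(\theta_I)/2$ of $\theta_I$. Factoring $D_\sigma$ along complex lines through $\theta_I$ therefore shows that $D_\sigma \approx D_\sigma(\theta_I)$ on $3I$. Both $D_\sigma$ and $D_\sigma \Phi_\sigma$ are polynomials of degree at most $n$ which are $O(D_\sigma(\theta_I))$ on $3I$. By Markov's inequality and the quotient rule,
\begin{equation} |\partial^\alpha D_\sigma| \lesssim_\alpha \delta^{-|\alpha|} D_\sigma(\theta_I), \qquad \|\partial^\alpha \Phi_\sigma\| \lesssim_\alpha \delta^{-|\alpha|} \qquad \text{on } 3I. \label{markov} \end{equation}
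This proves the first assertion.

Let $\mathcal F$ consist of the coordinates $\theta_1,\ldots,\theta_\ell$ and the entries of the matrices $\delta^{|\alpha|} \partial^\alpha \Phi_\sigma$ with $|\alpha| \leq 2n$ and $\sigma \in S_k$. These are $O(\log 2k)$ real rational functions of bounded degree. By \eqref{markov}, they are $O(1)$ on the union $U$ of the cubes in $\mathcal W_\delta$.

For any fixed $\eta \in \R^\ell$, the function $D_\sigma^2 \partial_\eta \Phi_\sigma$ is a polynomial of degree at most $2n$. Expand it in a Taylor series about any point $\theta \in I$, and compute the coefficients by the product rule and \eqref{markov}. The result is that
\begin{equation} N_I(\eta) \lesssim \max_{f \in \mathcal F} |\partial_\eta f(\theta)| \qquad \text{for every } \theta \in I. \label{jetbound} \end{equation}
Given $\theta \in I$, choose $f_1,\ldots,f_\ell \in \mathcal F$ so as to maximize $|df_1 \wedge \cdots \wedge df_\ell|$ at $\theta$. The maximum is positive because $\mathcal F$ contains the coordinates. By Cramer's rule, each $df(\theta)$ with $f \in \mathcal F$ is a linear combination of the $df_j(\theta)$ with coefficients of magnitude at most $1$. By \eqref{jetbound}, $B_I$ then contains a fixed multiple of the frame dual to $df_1(\theta),\ldots,df_\ell(\theta)$. Hence
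\[ |B_I|^{-1} \lesssim |df_1 \wedge \cdots \wedge df_\ell|(\theta). \]
Integrating over $I$ and summing over $I$ gives
\[ \sum_{I \in \mathcal W_\delta} \frac{|I|}{|B_I|} \lesssim \sum_{f_1,\ldots,f_\ell \in \mathcal F} \int_U |df_1 \wedge \cdots \wedge df_\ell|. \]
Each map $(f_1,\ldots,f_\ell)$ sends $U$ into a ball of bounded radius. By B\'ezout's theorem, each point has boundedly many nondegenerate preimages. The area formula shows that every integral on the right is $O(1)$, which proves \eqref{packing}.

The inequality \eqref{counting} is trivial when $\delta \approx 1$. For smaller $\delta$, all of $U$ lies within distance $C\delta$ of $Z$. Proposition \ref{zeroprop} then gives $|U| \lesssim \delta \log 2k$, and \eqref{counting} follows.

Finally, suppose the bracket has constant rank $\rho$. Then
\[ D_\sigma(\theta) = \sum_{j=0}^{\rho/2} \sigma^{n-2j} a_j(\theta) \]
for polynomials $a_j$ which do not depend on $\sigma$. For real $\theta$, the number $a_j(\theta)$ is the $j$-th elementary symmetric function of the squares of the nonzero $b_1,\ldots,b_{\rho/2}$, so it is strictly positive. By compactness, all the $a_j$ have positive real part on some complex neighborhood of $[-2,2]^\ell$. No $D_\sigma$ vanishes there. Thus $r$ is bounded below independently of $k$, and $\# \mathcal W$ is bounded.
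\end{proof}

\subsection{Completion of the Proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
By \eqref{chain}, only \eqref{l1bound} needs to be proved. By dilation invariance, it suffices to bound the $L^1$ norm of the kernel of $F(L)$ itself.

Choose smooth functions $\psi_1,\ldots,\psi_{2m}$ such that
\[ \sum_{\lambda \in 2^{\mathbb Z}} \sum_{\iota=1}^{2m} \psi_\iota(\mu/\lambda) = 1 \qquad (\mu \neq 0). \]
This can be done in such a way that each $\psi_\iota$ is supported, after a signed permutation of the coordinates, in the set
\[ \set{a(1,\theta)}{ \tfrac12 \leq a \leq 2, \ \theta \in [-2,2]^\ell}. \]
Fix a power of two $\lambda_0 \approx 1$ with $\lambda_0 \geq 2 \sqrt n$, and let $\psi(\mu)$ be the part of the sum with $\lambda \leq \lambda_0$. Then $\psi$ extends smoothly across the origin and equals $1$ for $|\mu| \leq \sqrt n$. Let $H(\tau) := e^\tau F(\tau)$. Since $F$ is supported in $[-1,1]$, \eqref{gap} shows that the kernel of $F(L)$ is $K[H,\psi]$.

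Make a Littlewood--Paley decomposition $H = \sum_R H_R$ over $R = 2,4,8,\ldots$, in which $\widehat{H}_R$ is supported in $[-R,R]$ and $\|H_R\|_2 \lesssim_s R^{-s} \|F\|_{H^s}$. By Proposition \ref{plancherel}, the series $\sum_R K[H_R,\psi]$ converges in $L^2$ to $K[H,\psi]$. It therefore suffices to show that, for every $\epsilon > 0$,
\begin{equation} \| K[H_R,\psi] \|_1 \leq C_{G,L,\epsilon} R^{(d+\gamma)/2 + 2\epsilon} \|H_R\|_2. \label{goal} \end{equation}

The terms of $\psi$ with $\lambda < 1/R$ add up to $\chi(\mu) := \psi_0(R\mu)$ for a fixed test function $\psi_0$. This function forms a cell together with
\[ \Omega := \{|\mu| \leq C/R\}, \qquad B := \{|\nu| \leq R^{-2}\}, \qquad \Gamma := \{|x| \leq R\}, \]
because one may take $E = J_\nu$ in \eqref{tangent}. Here $|\Gamma| |\Omega^*|/|B| \approx R^d$, so by Lemma \ref{locallemma} these terms obey \eqref{goal}.

There remain $O(\log R)$ terms $\psi_\iota(\mu/\lambda)$ with $1/R \leq \lambda \leq \lambda_0$. Fix one of them, use the corresponding coordinates $\mu = a(1,\theta)$, and form the decomposition $\mathcal W$ with $k := R \lambda$. Note that $\delta_I \gtrsim 1/k \gtrsim 1/R$ for all $I$. For each $I \in \mathcal W$, define
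\begin{align*}
\chi_I(\mu) & := \psi_\iota(\mu/\lambda) \phi_I(\theta), \\
\Omega & := \set{a(1,\theta)}{\lambda/4 \leq a \leq 4 \lambda, \ \theta \in 3I}, \\
B & := \frac{c \lambda}{R} \set{ h (1,\theta_I) + (0,\eta)}{ |h| \leq 1, \ \eta \in B_I}, \\
\Gamma & := \set{x}{|x| \leq R, \ |J(\theta_I) x| \leq C \delta_I R}.
\end{align*}
If $c$ is small and $C$ is large, these objects form a cell. The three properties are checked as follows.
\begin{enumerate}
\item Every $\nu \in B$ satisfies $|\nu| \lesssim c \lambda / R \lesssim c \lambda \delta_I$. The support of $\chi_I$ lies at distance $\gtrsim \lambda \delta_I$ from the complement of $\Omega$, and the derivatives of $\chi_I$ of order $j$ are $O((\lambda \delta_I)^{-j})$.

\item Let $\mu = a(1,\theta) \in \Omega$. Any $\nu \in B$ can be written as
\[ \nu = \frac{c \lambda}{R} \left( h(1,\theta) + (0,\eta') \right), \qquad \eta' := \eta + h (\theta_I - \theta). \]
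By Lemma \ref{packlemma}, $N_I(\eta') \lesssim 1$. Since
\[ \partial_{\eta'} \Phi_\sigma(\theta) = - \sigma (\sigma + J(\theta))^{-1} J_{(0,\eta')} (\sigma + J(\theta))^{-1}, \]
Proposition \ref{resolventprop} gives $J_{(0,\eta')} = A_0 J(\theta) + J(\theta) A_0' + E_0$, where $\|A_0\| + \|A_0'\| \lesssim 1$ and $\|E_0\| \lesssim 1/k$. Thus
\[ J_\nu = \frac{c \lambda}{R a} \left( (h + A_0) J_\mu + J_\mu A_0' \right) + \frac{c \lambda}{R} E_0. \]
This is \eqref{tangent}, because $a \approx \lambda$ and $\lambda/(Rk) = R^{-2}$.

\item If $\mu \in \Omega$, $|x| \leq R$, and $|J_\mu x| \leq 1$, then
\[ |J(\theta_I) x| \lesssim \lambda^{-1} + \delta_I R = R/k + \delta_I R \lesssim \delta_I R. \]
\end{enumerate}

Let $V_I := R^{-n} |\Gamma|$, which is the measure of the set of $|x| \leq 1$ with $|J(\theta_I) x| \leq C \delta_I$. One has $|\Omega^*| \lesssim \lambda^m |I|$ and $|B| \approx (\lambda/R)^m |B_I|$. Lemma \ref{locallemma} therefore gives
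\[ \| K[H_R,\chi_I] \|_1 \lesssim_\epsilon R^{d/2 + \epsilon} \left( V_I \frac{|I|}{|B_I|} \right)^{1/2} \|H_R\|_2. \]
By the Cauchy--Schwarz inequality and \eqref{packing},
\[ \sum_{I \in \mathcal W_\delta} \| K[H_R,\chi_I] \|_1 \lesssim_\epsilon R^{d/2+\epsilon} (\log R)^{\ell/2} \Big( \sum_{I \in \mathcal W_\delta} V_I \Big)^{1/2} \|H_R\|_2. \]
Only $O(\log R)$ values of $\delta$ occur. Thus \eqref{goal} will follow from the estimate
\begin{equation} \sum_{I \in \mathcal W_\delta} V_I \leq C_{G,L} R^\gamma \log R. \label{last} \end{equation}

If the bracket has constant rank, then \eqref{last} is immediate from Lemma \ref{packlemma}. In general, the sum can be bounded in two ways. First, by compactness, each $J(\theta_I)$ has at least $\rho$ singular values which exceed a positive constant depending on $G$ and $L$. Hence $V_I \leq C_{G,L} \delta^\rho$, and \eqref{counting} gives
\begin{equation} \sum_{I \in \mathcal W_\delta} V_I \leq C_{G,L} \, \delta^{\rho + 1 - \ell} \log R. \label{rankbound} \end{equation}
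Second, consider the sectors $\set{a(1,\theta)}{c \leq a \leq 2c, \ \theta \in I}$ for $I \in \mathcal W_\delta$. They are essentially disjoint, they lie in the unit ball, and each has measure $\approx \delta^\ell$. If $\mu$ belongs to the sector over $I$ and $x$ belongs to the set defining $V_I$, then $|J_\mu x| \lesssim \delta$. So \eqref{sublevel} gives
\[ \sum_{I \in \mathcal W_\delta} V_I \leq C_{G,L} \, \delta^{\kappa - \ell}. \]
Since $1/R \lesssim \delta \leq 1$ and $\ell = m-1$, the better of these two bounds implies \eqref{last}.
\end{proof}

\section{Verifying the Hypotheses} \label{appsec}

\subsection{Second Layers of Dimension at Most Four}

A nonzero skew-symmetric matrix has rank at least two. Thus $\gamma \leq \max\{0,m-4\}$ on every group, and $\gamma = 0$ when $m \leq 4$. If $m \geq 5$, then $m \leq n(n-1)/2$ forces $n \geq 4$ and hence $d \geq 9$. So every group with $d \leq 8$ has $m \leq 4$.

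As for the constants, the only step in the proof of Theorem \ref{mainthm} at which they depend on the group is \eqref{last}. The two largest singular values of $J_\mu$ are equal and are at least $|\mu|/\sqrt n$. Consequently $V_I \lesssim \delta_I^2$, and \eqref{rankbound} holds with $2$ in place of $\rho$ and with a dimensional constant. This proves the positive assertions of Theorem \ref{smallthm}. Since $d + m - 4 = Q - 4$, it also proves the general bound in Corollary \ref{maincor}. Parts 1 and 2 of that corollary can be read off from the definition of $\gamma$.

\subsection{Semistable Brackets}

For part 3, let $\Delta(t) := \det (1 - J_t^2)^{1/2} \geq 1$ for $t \in \R^m$. This is the Euclidean norm of the wedge product of the rows of the $n \times 2n$ matrix $[\, 1 \ \ J_t \,]$. Gressman's theorem \cite[Theorem 4 and Section 6]{gressman24} states, for this form, that
\begin{equation} \int_{\R^m} \Delta(t)^{-2m/n} \, dt < \infty \label{gressmanbound} \end{equation}
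whenever the bracket is semistable. In the notation of that paper, $p = n$, $q = 2n$, and the number of parameters is $m$. With the adapted vectors $(X_j,0)$ and $(-J_t X_j,X_j)$, the two polynomial matrices which define the weight are the identity and $z \mapsto -J_z$. The weight is therefore constant in $t$, and semistability makes it positive.

The set of $|x| \leq 1$ with $|J_\mu x| \leq \delta$ has measure $\lesssim \Delta(\mu/\delta)^{-1}$. The left-hand side of \eqref{sublevel} is thus at most a constant times
\[ \int_{|\mu| \leq 1} \Delta(\mu/\delta)^{-1} \, d\mu. \]
If $2m \leq n$, then \eqref{gressmanbound} shows that this integral is $O(\delta^m)$. If $2m > n$, then \eqref{gressmanbound} and H\"older's inequality show that it is $O(\delta^{n/2})$. Hence $\min\{m,n/2\}$ is a sublevel exponent, and $\gamma = 0$ when $n \geq 2m-2$. This completes the proof of Corollary \ref{maincor}.

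\section{Optimality of the Dimensions} \label{examplesec}

This section proves the last assertion of Theorem \ref{smallthm}. Implicit constants here may depend on $s$ and on the Lebesgue exponent.

Identify $\g_1$ with the quaternions. Write $\mu = (\mu_+,\mu_-) \in \R^3 \times \R^2$, where $\mu_+$ is any imaginary quaternion and $\mu_-$ lies in a fixed plane of imaginary quaternions. Define the bracket through \eqref{jdef} by
\[ J_\mu x := \mu_+ x + x \mu_-. \]
(The Euclidean norm of $\mu$ differs from the Hilbert--Schmidt norm of $J_\mu$ only by a constant factor.) Left and right multiplication commute, and the eigenvalues of $J_\mu$ are $\pm i b_1$ and $\pm i b_2$, where
\[ b_1 := |\mu_+| + |\mu_-|, \qquad b_2 := |\mu_+| - |\mu_-|. \]
This group has $n=4$, $m=5$, and $\rho = 2$, so Theorem \ref{mainthm} gives $\thr_+ \leq 5$. It remains to show that $\thr_- \geq 5$.

As in \cite{mm16}, the lower bound will come from heat kernels at complex times. They will be tested here near the cone $b_2 = 0$. Fix a nonzero $\phi \in C_c^\infty((1,2))$ with $\phi \geq 0$. For large $R$ and integers $t \in [R,2R]$, define $g_t$ by
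\[ g_t^\mu(x) := i \, \phi(|x|^2/R^2) \, \phi(b_1) \, \phi(t b_2) \, e^{i \Theta}, \qquad \Theta := t b_1 - \frac{|x|^2}{4} b_2 \cot (t b_2). \]

\begin{proposition} \label{testprop}
For all large $R$,
\[ \Re \ang{p_{1-it}, g_t} \gtrsim 1 \quad \text{for each } t, \qquad \text{and} \qquad \sup_{G} \sum_t |g_t| \lesssim R^{-9/2}. \]
\end{proposition}
\begin{proof}
Let $z := 1 - it$, and set
\[ c_j := \frac{b_j}{4 \sinh (z b_j)}, \qquad \alpha_j := \frac{b_j}{4} \coth (z b_j). \]
By \eqref{mehler} and polar coordinates in each of the two planes, the image of the measure $p_z^\mu(x) \, dx$ under $x \mapsto y := |x|^2$ has density
\begin{equation} c_1 c_2 \, \frac{e^{-\alpha_2 y} - e^{-\alpha_1 y}}{\alpha_1 - \alpha_2}. \label{density} \end{equation}
On the support of $g_t^\mu$, both $b_1$ and $\beta := t b_2$ lie in $[1,2]$, and $y \approx R^2$. There one has $\Re \alpha_1 \gtrsim 1$ and $c_1/\alpha_1 = 2 e^{-z b_1}/(1 + e^{-2 z b_1})$. Expanding about $z b_2 = -i \beta$ gives
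\[ c_2 = \frac{i \beta}{4 t \sin \beta} + O(R^{-2}), \qquad \alpha_2 = \frac{i \beta \cot \beta}{4t} + \frac{\beta^2}{4 t^2 \sin^2 \beta} + O(R^{-3}). \]
The density \eqref{density} therefore equals
\[ i e^{i \Theta} \, \frac{\beta}{2 t \sin \beta} \, \frac{e^{-b_1}}{1 + e^{-2 z b_1}} \exp \left( - \frac{y \beta^2}{4 t^2 \sin^2 \beta} \right) + O(R^{-2}). \]
Because $|e^{-2zb_1}| < 1$, the number $(1 + e^{-2zb_1})^{-1}$ has real part at least $1/2$. The product of \eqref{density} with $\overline{i e^{i\Theta}}$ thus has real part $\gtrsim R^{-1}$. The variable $y$ ranges over a set of measure $\approx R^2$, and $\mu$ over a set of measure $\approx R^{-1}$. Plancherel's theorem gives the first assertion.

For the second, compute $g_t(x,u)$ by Fourier inversion, using polar coordinates in $\mu_+$ and in $\mu_-$. Note that $|\mu_\pm| \approx 1$ on the support. The Fourier transform of surface measure on the unit sphere in $\R^j$ has the form $\sum_\pm e^{\pm i |u|} a_\pm(|u|)$, where the $a_\pm$ are symbols of order $-(j-1)/2$ on $[0,\infty)$ (see \cite[Chapter VIII]{stein}). Hence $g_t(x,u)$ is a sum of four terms of the form
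\[ \phi(y/R^2) \iint e^{i (\Theta + w_1 b_1 + w_2 b_2)} \phi(b_1) \, \phi(t b_2) \, a(b_1,b_2) \, db_1 \, db_2. \]
In each term, the real numbers $w_1, w_2$ are independent of $t$ and satisfy $|w_1 \pm w_2| = |u_\pm|$. The amplitude $a$ and its derivatives are $O((1+|u_+|)^{-1} (1 + |u_-|)^{-1/2})$. In the variables $b_1$ and $\beta$, the phase is
\[ (t + w_1) b_1 + \frac{1}{t} \left( w_2 \beta - \frac{y}{4} \beta \cot \beta \right). \]
The first and second derivatives of $\beta \cot \beta$ are strictly negative on $[1,2]$.

If $|t + w_1| \geq R$, integration by parts in $b_1$ shows that the term is $O(R^{-10})$. If $|w_2| \leq c R^2$ for a small constant $c$, integration by parts in $\beta$ gives the same bound. In the remaining case, $|w_1| \leq 3R$ and $|w_2| > cR^2$, so $|u_\pm| \gtrsim R^2$ and the amplitude is $O(R^{-3})$. Integrate by parts twice in $b_1$ and apply van der Corput's lemma in $\beta$, where the second derivative of the phase has size $\approx R$. Since $db_2 = d\beta/t$, the term is
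\[ \lesssim R^{-3} R^{-1} R^{-1/2} (1 + |t + w_1|)^{-2}. \]
Summing over the integers $t \in [R,2R]$ completes the proof.
\end{proof}

Now suppose that $s > \thr_-$ and $1 < q < 2$. Let $\varepsilon_t$ be independent random signs, and define
\[ T(\tau) := \sum_t \varepsilon_t e^{i t \tau}, \qquad F(\tau) := e^{-\tau/2} T(\tau), \qquad g := \sum_t \varepsilon_t g_t. \]
Then $F(L) p_{1/2} = \sum_t \varepsilon_t p_{1-it}$. By Bernstein's inequality and interpolation, the scale-invariant $L^\infty$ Sobolev norm of $F$ of order $s$ is $\lesssim R^s \|T\|_\infty$. The Salem--Zygmund inequality (see \cite[Chapter 6]{kahane}) gives $\mathbb E \|T\|_\infty \lesssim (R \log R)^{1/2}$.

For every choice of signs, $\|g\|_\infty \lesssim R^{-9/2}$ by Proposition \ref{testprop}, and $\|g\|_2 \lesssim R^{C}$ by Plancherel's theorem. Hence $\|g\|_{q'} \lesssim R^{-9/2 + C'/q'}$, with $C'$ independent of $q$. It follows that
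\[ R \lesssim \Re \sum_t \ang{p_{1-it},g_t} = \Re \, \mathbb E \ang{F(L) p_{1/2}, g} \lesssim R^{s} (R \log R)^{1/2} R^{-9/2 + C'/q'}. \]
Letting $R \to \infty$ and then $q \to 1$ gives $s \geq 5$. All three thresholds therefore equal $5 = (d+1)/2$.

For $d = 9 + j$, take the product of this group with $\R^j$. The values of $m$ and $\rho$ are unchanged, so $\thr_+ \leq (d+1)/2$. The kernel $p_{1-it}$ is multiplied by the Euclidean heat kernel, which has modulus $\approx R^{-j/2}$ on the ball of radius $R$. Multiply $g_t$ by the phase of this factor and by the indicator function of that ball. The first bound in Proposition \ref{testprop} gains a factor of $R^{j/2}$ and the second is unaffected. The same argument gives $\thr_- \geq 5 + j/2$, and the proof of Theorem \ref{smallthm} is complete.

\section{Concluding Remarks} \label{remarksec}

\begin{itemize}
\item Theorem \ref{mainthm} contains the two-step results with threshold $d/2$ named in the introduction. M\'etivier groups, Heisenberg--Reiter groups, and the free group on three generators have constant rank. On a M\'etivier group one has $|J_\mu x| \approx |\mu| |x|$, with constants depending on the group, and $m < n$. So $m$ is a sublevel exponent. Sublevel exponents add under direct products, which accounts for products of M\'etivier groups.

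\item When $\gamma > 0$, Theorem \ref{mainthm} gives only an upper bound. Section \ref{examplesec} shows that the bound is attained for some groups with $\gamma = 1$, but no claim is made that it is attained in general. The argument also says nothing about the endpoint $s = d/2$. Nor does it give the loss of $(d-1)|1/p-1/2|$ derivatives for the wave equation obtained in \cite{mm24} on M\'etivier groups, since Lemma \ref{locallemma} does not detect concentration near the wave front.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{christ} M.~Christ, \emph{$L^p$ bounds for spectral multipliers on nilpotent groups}, Trans. Amer. Math. Soc. \textbf{328} (1991), 73--81.

\bibitem{folland} G.~B.~Folland, \emph{Harmonic Analysis in Phase Space}, Princeton University Press, 1989.

\bibitem{gressman19} P.~T.~Gressman, \emph{On the Oberlin affine curvature condition}, Duke Math. J. \textbf{168} (2019), 2075--2126.

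\bibitem{gressman24} P.~T.~Gressman, \emph{Generalized sublevel estimates for form-valued functions and related results for Radon-like transforms}, arXiv preprint, July 2024.

\bibitem{hy} Z.~Han and Z.~Yang, \emph{A sharp spectral multiplier theorem on the Engel group}, arXiv:2610.08976.

\bibitem{hebisch} W.~Hebisch, \emph{Multiplier theorem on generalized Heisenberg groups}, Colloq. Math. \textbf{65} (1993), 231--239.

\bibitem{hz} W.~Hebisch and J.~Zienkiewicz, \emph{Multiplier theorem on generalized Heisenberg groups II}, Colloq. Math. \textbf{69} (1995), 29--36.

\bibitem{hormander} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators II}, Springer, 1983.

\bibitem{kahane} J.-P.~Kahane, \emph{Some Random Series of Functions}, 2nd ed., Cambridge University Press, 1985.

\bibitem{martini12} A.~Martini, \emph{Analysis of joint spectral multipliers on Lie groups of polynomial growth}, Ann. Inst. Fourier \textbf{62} (2012), 1215--1263.

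\bibitem{martini15} A.~Martini, \emph{Spectral multipliers on Heisenberg--Reiter and related groups}, Ann. Mat. Pura Appl. \textbf{194} (2015), 1135--1155.

\bibitem{mm13} A.~Martini and D.~M\"uller, \emph{$L^p$ spectral multipliers on the free group $N_{3,2}$}, Studia Math. \textbf{217} (2013), 41--55.

\bibitem{mm14} A.~Martini and D.~M\"uller, \emph{Spectral multiplier theorems of Euclidean type on new classes of two-step stratified groups}, Proc. Lond. Math. Soc. \textbf{109} (2014), 1229--1263.

\bibitem{mm16} A.~Martini and D.~M\"uller, \emph{Spectral multipliers on 2-step groups: topological versus homogeneous dimension}, Geom. Funct. Anal. \textbf{26} (2016), 680--702.

\bibitem{mm24} A.~Martini and D.~M\"uller, \emph{An FIO-based approach to $L^p$-bounds for the wave equation on 2-step Carnot groups: the case of M\'etivier groups}, arXiv:2406.04315.

\bibitem{mmn} A.~Martini, D.~M\"uller, and S.~Nicolussi Golo, \emph{Spectral multipliers and wave equation for sub-Laplacians: lower regularity bounds of Euclidean type}, J. Eur. Math. Soc. \textbf{25} (2023), 785--843.

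\bibitem{mame} G.~Mauceri and S.~Meda, \emph{Vector-valued multipliers on stratified groups}, Rev. Mat. Iberoamericana \textbf{6} (1990), 141--154.

\bibitem{ms} D.~M\"uller and E.~M.~Stein, \emph{On spectral multipliers for Heisenberg and related groups}, J. Math. Pures Appl. \textbf{73} (1994), 413--440.

\bibitem{niedorf} L.~Niedorf, \emph{Spectral multipliers on two-step stratified Lie groups with degenerate group structure}, arXiv:2501.16262.

\bibitem{stein} E.~M.~Stein, \emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.

\end{thebibliography}

\end{document}
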